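# Bounded volume for compact center foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pugh asked whether the leaves of a compact center foliation of a partially hyperbolic diffeomorphism have uniformly bounded volume. We prove that they do for every dynamically coherent $C^1$ diffeomorphism, in all dimensions. Without assuming coherence, we obtain the same conclusion if the diffeomorphism is absolutely partially hyperbolic, or is chain recurrent, or has one-dimensional center. One step of the proof resembles the covering-number method of Jäger and Keller for invariant graphs.

## 1. Introduction

Let $M$ be a closed connected manifold. A $C^1$ diffeomorphism $f$ of $M$ is *partially hyperbolic* if there are a Riemannian metric and a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles such that
$$\lambda_s:=\max\|Df|_{E^s}\|<1,\qquad \lambda_u:=\max\|Df^{-1}|_{E^u}\|<1,$$
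and $\|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|$ for unit vectors of the three bundles based at the same point. It is *absolutely* partially hyperbolic if the last inequalities also hold for vectors based at different points.

Foliations are continuous, with $C^1$ leaves tangent to a continuous plane field. The bundles $E^s,E^u$ are tangent to invariant foliations $W^s,W^u$. A *compact center foliation* is an $f$-invariant foliation $W^c$ tangent to $E^c$ with all leaves compact. We call $f$ *dynamically coherent* if $W^c$ subfoliates invariant foliations tangent to $E^s\oplus E^c$ and to $E^c\oplus E^u$.

A foliation of a closed manifold by compact leaves can have leaves of unbounded volume, as shown by Sullivan [Su] and Epstein–Vogt [EV]. Pugh asked whether a center foliation can behave in this way; see [RRU, Problem 48] and the first part of the Main Question in [Go]. The conjecture that it cannot is recorded in [BB].

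### Previous results

Bounded volume was known in the following cases. All of them assume dynamical coherence or unique integrability of $E^c$.

- Gogolev [Go] treated $\dim E^s=\dim E^u=1$, a case also obtained by Bohnet and by Carrasco. He also treated $\dim E^c=1$ with $\dim E^s,\dim E^u\le 2$, and asked about higher-dimensional centers.
- Carrasco [Ca1] proved it if every periodic center leaf has finite holonomy, and deduced it for complete center foliations. In [Ca2] he treated $\dim E^c=1$.
- De Martino and Martinchich [DM] treated $\dim E^u=1$ or $\dim E^s=1$. Together with [Go], this covers $\dim M\le5$.

Conversely, Bohnet and Bonatti [BB] proved that bounded volume implies dynamical coherence and plaque expansivity.

### New results

**Theorem A.** *Let $f$ be a $C^1$ partially hyperbolic diffeomorphism with a compact center foliation. The center leaves have uniformly bounded volume under any one of the following hypotheses:*

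- (a) *$f$ is dynamically coherent, or $E^c$ is uniquely integrable;*
- (b) *$f$ is absolutely partially hyperbolic;*
- (c) *$\dim E^c=1$;*
- (d) *every point is chain recurrent, for instance if $f$ is transitive or volume preserving.*

Part (a) answers the bounded-volume question in the settings of [Go, Ca1, DM], with no further hypothesis. Part (b) answers it completely for absolute partial hyperbolicity. Combining (a) with [BB] gives a characterization.

**Corollary.** *A compact center foliation has uniformly bounded leaf volume if and only if $f$ is dynamically coherent.*

In cases (b), (c) and (d), coherence and plaque expansivity are therefore automatic. Part (c) uses a general fact that needs no hyperbolicity.

**Theorem B.** *Let a $C^1$ diffeomorphism $f$ of $M$ preserve a foliation with all leaves compact. For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\operatorname{vol}(f^nL)\le C_\varepsilon e^{\varepsilon|n|}\operatorname{vol}(L)\qquad\text{for all leaves }L\text{ and all }n\in\mathbb Z .$$

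We do not settle the case in which none of (a)–(d) is assumed. By the Corollary, what remains is exactly whether a compact center foliation can fail to be dynamically coherent. Nor do we address the second part of Pugh's question, on finite covers fibering over Anosov diffeomorphisms.

### Method

Jäger and Keller [JK] study compact invariant sets of skew products with negative fibre exponents. They use a semiuniform ergodic theorem to turn information on invariant measures into uniform estimates. They then show that the number of small balls needed to cover a fibre is monotone along orbits. A connected fibre collapses to a point, and continuity follows from compactness.

One step of our proof resembles this covering argument. Our "small balls" are sets lying near a single leaf of an invariant set $K$ on which the leaves are already known to vary continuously. If a leaf stays near $K$, its covering number by such sets falls to one, whatever its volume (§5). This lets continuity spread outward from $K$ (§6). The semiuniform ergodic theorem gives Theorem B.

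We also borrow Epstein's bad sets [Ep1], Bowen's shadowing construction as used for center leaves in [Ca1], the continuum arguments of Mañé [Ma] and Kato [Ka], and a comparison of growth rates in the spirit of Brin [Br].

## 2. Preliminaries

Write $L(x)$ for the center leaf of $x$ and $v(x)$ for its volume. The words "leaf" and "saturated" refer to $W^c$ unless stated otherwise, and $\operatorname{sat}S$ is the union of the leaves meeting $S$. Invariant means $fS=S$.

Let $d^s,d^c,d^u$ be the leafwise distances and $d_H$ the Hausdorff distance. Let $N_r(S)$ be the closed $r$-neighborhood of $S$ in $M$, and let $W^s_r(S)$, $W^u_r(S)$ be the closed $r$-neighborhoods for $d^s$, $d^u$. A continuum is a nonempty compact connected set.

### Compact foliations

We use four standard facts; see [Ep2] or [Ca1, §2].

**(F1)** If $x_j\to x$, every point of $L(x)$ is a limit of points of $L(x_j)$. Hence closures of saturated sets are saturated. Inside a saturated set, the saturation of a relatively open set is relatively open.

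**(F2)** The function $v$ is lower semicontinuous, and $\inf v>0$.

**(F3)** If $x_j\to x$ and $v(x_j)$ is bounded, then $L(x_j)\to L(x)$ in $d_H$. Indeed, bounded volume gives bounded intrinsic diameter, and limits of leafwise paths of bounded length are leafwise paths. In particular, a compact set on which $v$ is bounded has compact saturation.

**(F4)** (Epstein's theorem.) If the leaf space of $M$ is Hausdorff, then all holonomy groups are finite and $v$ is bounded.

Call a compact saturated set $K$ *Hausdorff* if $x\mapsto L(x)$ is $d_H$-continuous on $K$. In such a set, compact subsets have compact saturation. By (F4), our goal is to prove that $M$ is Hausdorff in this sense.

### Local product structure

An *$su$-path* from $x$ to $w$ is a triple $P=(x,z,w)$ with $z\in W^s(x)$ and $w\in W^u(z)$. Its *corner* is $z$ and its length is $|P|=d^s(x,z)+d^u(z,w)$.

The local unstable discs through a center plaque form a $C^1$ disc tangent to $E^c\oplus E^u$, and likewise for stable discs. This does not require coherence; see [HPS, Theorem 6.1] and [Go, §3.2]. Uniform transversality gives $A\ge1$ and small $r_0,r_1>0$, with $Ar_0<r_1$, such that the following hold.

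**(P1)** If $d(x,y)\le r_0$, there is exactly one $su$-path $\Pi(x,y)=(x,z,w)$ of length at most $r_1$ with $d^c(w,y)\le r_1$. It depends continuously on $(x,y)$, and $|\Pi(x,y)|\le A\,d(x,y)$. The same holds with $s$ and $u$ exchanged.

**(P2)** The $su$-paths of length at most $r_1$ form a compact set. On it, $P\mapsto|f^nP|$ is continuous for each $n\in\mathbb Z$.

Here (P2) holds because the strong leaves are simply connected and vary continuously in the $C^1$ topology on compact parts.

By uniqueness, an $su$-path from $x$ to $w$ of length at most $r_0$ equals $\Pi(x,w)$. Sufficiently close points $x,w$ of a fixed compact leaf satisfy $d^c(x,w)\le r_1$, so $\Pi(x,w)$ is trivial. This gives:

**(P3)** For each leaf $C$, no $su$-path of sufficiently small positive length has both endpoints in $C$.

### Two sufficient conditions

**(C)** There is $r_*\in(0,r_0/2)$ with the following property. If $\alpha\in\{s,u\}$, $d^\alpha(x,y)\le r_*$ and $d^c(x,x')\le r_*$, then $\Pi(x',y)$ consists of an $\alpha$-leg only.

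Thus under (C) a short stable or unstable leg can be slid continuously, with both endpoints moving in their center leaves.

Dynamical coherence implies (C), because the center-stable leaves are subfoliated by $W^c$ and $W^s$, and similarly for center-unstable leaves [BW]. Unique integrability of $E^c$ also implies (C). For $\alpha=s$, intersect the local stable saturation of the center plaque of $x$ with the local unstable saturation of the center plaque of $y$. The result is a manifold through $y$ tangent to $E^c$, so its component through $y$ lies in $L(y)$. The case $\alpha=u$ is symmetric.

**(G)** There are $\kappa_+\in(1,\lambda_u^{-1})$ and $\kappa_-\in(1,\lambda_s^{-1})$ such that every embedded $C^1$ arc $\gamma$ in a leaf satisfies $\operatorname{length}(f^{\pm n}\gamma)=O(\kappa_\pm^n)$ as $n\to\infty$.

Both conditions are symmetric under $f\leftrightarrow f^{-1}$. Sections 4–6 prove the following.

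**Theorem C.** *If (C) or (G) holds, then $v$ is bounded.*

This gives Theorem A(a). Absolute partial hyperbolicity implies (G), which gives (b). If $\dim E^c=1$, an embedded arc $\gamma\subset L$ satisfies $\operatorname{length}(f^n\gamma)\le\operatorname{vol}(f^nL)$. So Theorem B implies (G), which gives (c). Finally, §7 shows that chain recurrence implies (C), which gives (d).

## 3. Proof of Theorem B

We use the additive case of the semiuniform ergodic theorem [Sc, SS], also stated in [JK, §2]. Let $F$ be a continuous self-map of a compact metric space and let $\varphi$ be continuous. If $\varphi$ has integral less than $\varepsilon$ for every invariant probability measure, then $\sum_{i<n}\varphi\circ F^i\le n\varepsilon$ everywhere, for all large $n$.

We keep the notation $L(x)$, $v$, $d^c$ for the given foliation. Let $\mu_L$ be the normalized volume of the leaf $L$. Let $\mathcal P$ be the weak-$*$ closure of the set of all $\mu_L$.

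**Step 1.** *For $\mu\in\mathcal P$ and every bounded Borel function $u$,*
$$\mu(u)=\int\mu_{L(x)}(u)\,d\mu(x).\tag{1}$$

Choose a continuous $\psi\ge0$ on $[0,\infty)$, positive at $0$ and supported near $0$, such that $\int_{L(x)}\psi(d^c(x,y))\,d\mathrm{vol}(y)\le1$ for all $x$. Put
$$Tu(x)=u(x)+\int_{L(x)}\psi(d^c(x,y))\,\bigl(u(y)-u(x)\bigr)\,d\mathrm{vol}(y).$$
This is a Markov operator. It preserves $C(M)$, because plaques vary continuously in the $C^1$ topology. Its kernel is symmetric, so it preserves every $\mu_L$, and hence every $\mu\in\mathcal P$.

Each leaf $L$ is compact and connected. So on $L$ the transition probabilities of some power of $T$ are bounded below by a positive multiple of $\mu_L$. By Doeblin's theorem, $T^nu(x)\to\mu_{L(x)}(u)$ for every $x$. Dominated convergence gives (1) for continuous $u$, and the monotone class theorem extends it to bounded Borel $u$.

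**Step 2.** Let $J>0$ be the leafwise Jacobian of $f$. Define
$$F\mu=\frac{f_*(J\mu)}{\mu(J)},\qquad \varphi(\mu)=\log\mu(J),\qquad b(\mu)=\mu(1/v).$$
The maps $F$ and $\varphi$ are continuous. Since $F\mu_L=\mu_{fL}$, we have $F\mathcal P\subset\mathcal P$ and
$$\sum_{i<n}\varphi(F^i\mu_L)=\log\frac{\operatorname{vol}(f^nL)}{\operatorname{vol}(L)}.\tag{2}$$

By (F2), $b$ is a finite, positive Borel function on $\mathcal P$. For $u=J/(v\circ f)$, a change of variables gives $\mu_{L(x)}(u)=1/v(x)$. Hence (1) yields $b(F\mu)=b(\mu)/\mu(J)$, that is,
$$\varphi=\log b-\log b\circ F.$$

Take any ergodic $F$-invariant probability measure on $\mathcal P$. By Poincaré recurrence, the Birkhoff sums of $\varphi$ are bounded along a subsequence at almost every point. By Birkhoff's theorem, $\varphi$ has integral zero. Ergodic decomposition extends this to all invariant measures.

The semiuniform ergodic theorem and (2) now prove Theorem B for $n\ge0$. For $n<0$, apply the result to $f^{-1}$. ∎

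## 4. Thickness near a Hausdorff set

Fix $r_*\in(0,r_0/2)$, chosen as in (C) when (C) is assumed. In §§4–5, $K$ is a nonempty invariant Hausdorff set. We do not assume that $v$ is bounded on $K$. The present section uses neither (C) nor (G).

The *thickness* of a nonempty set $S\subset M$ is
$$t(S)=\min_{C\subset K\text{ a leaf}}\ \sup_{x\in S}d(x,C).$$
It is monotone under inclusion and $1$-Lipschitz for $d_H$, and $t(\{x\})=d(x,K)$. Uniform continuity of $x\mapsto L(x)$ on $K$ gives a union property.

**(U)** For each $\varepsilon>0$ there is $\sigma>0$ as follows. If the sets of a family all have thickness at most $\sigma$ and all meet one ball of radius $\sigma$, then their union has thickness at most $\varepsilon$.

A number $g>0$ is a *gap* of $S$ if no $su$-path of length exactly $g$ has both endpoints in $S$.

**Lemma 4.1.** *For each $r\in(0,r_*]$ there is $\eta(r)>0$ such that every set of thickness at most $\eta(r)$ has a gap in $[\eta(r),r]$.*

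*Proof.* By (P3), each leaf $C\subset K$ has a gap $g_C\le r$. By (P2), $g_C$ is also a gap of $N_{2\eta_C}(C)$ for some $\eta_C\in(0,g_C]$. The leaves in $K$ form a $d_H$-compact family. So there are $C_1,\dots,C_p$ such that every leaf in $K$ lies in some $N_{\eta_{C_i}}(C_i)$. Take $\eta(r)=\min_i\eta_{C_i}$. ∎

Put $\eta_*=\eta(r_*)$. By uniform continuity, fix $\varepsilon_*>0$ such that $t(\operatorname{sat}S)\le\eta_*$ whenever $S\subset K$ and $t(S)\le\varepsilon_*$.

**Lemma 4.2.** *Let $\Gamma\subset K$ be a continuum and let $N\ge0$. Suppose that $t(f^i\Gamma)\le\varepsilon_*$ for all integers $i\le N$. Then any two leaves $C,C'$ meeting $\Gamma$ satisfy $d_H(C,C')\le r_*\lambda_u^N$.*

*Proof.* It suffices to prove $C\subset W^u_{r_*}(C')$ when $N=0$. The general case follows by applying this to $f^N\Gamma$ and pulling back.

The set $S=\operatorname{sat}\Gamma$ is a continuum, and $f^{-i}S$ has a gap $g_i\le r_*$ for each $i\ge0$. Fix $x\in C$. Let $Z_n$ be the set of $w\in S$ reached from $x$ by an $su$-path $P$ with
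$$|f^{-i}P|\le g_i\qquad(0\le i\le n).$$
The set $Z_n$ is compact and contains $x$. Since $K$ is Hausdorff, $\operatorname{sat}Z_n$ is closed.

Because the $g_i$ are gaps, the displayed inequalities are strict. So if $w\in Z_n$ and $y\in S$ is close to $w$, the path $\Pi(x,y)$ also satisfies them. Its endpoint lies in $L(y)$, and hence $y\in\operatorname{sat}Z_n$. By (F1), $\operatorname{sat}Z_n$ is open in $S$. Therefore $\operatorname{sat}Z_n=S$.

The compact sets $Z_n\cap C'$ are thus nonempty and nested. Take $w$ in their intersection. All backward iterates of $\Pi(x,w)$ have length at most $r_*$, so its stable leg is trivial. Hence $x\in W^u_{r_*}(C')$. ∎

**Lemma 4.3.** *For each $\varepsilon>0$ there are $m\in\mathbb N$ and $\delta>0$ as follows. If a continuum $S\subset N_\delta(K)$ satisfies $t(f^iS)\le\varepsilon_*$ for $|i|\le m$, then $t(S)\le\varepsilon$.*

*Proof.* Otherwise, take a Hausdorff limit of counterexamples with $m\to\infty$ and $\delta\to0$. It is a continuum $\Gamma\subset K$ with $t(\Gamma)\ge\varepsilon$ and $t(f^i\Gamma)\le\varepsilon_*$ for all $i\in\mathbb Z$. Letting $N\to\infty$ in Lemma 4.2 shows that $\Gamma$ lies in one leaf. So $t(\Gamma)=0$, a contradiction. ∎

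The next lemma says that a leaf which is thin at both ends of a passage near $K$ is thin throughout.

**Lemma 4.4.** *For each $\varepsilon\in(0,\varepsilon_*]$ there are $m$ and $\delta>0$ as follows. Let $L$ be a leaf with $f^iL\subset N_\delta(K)$ for $a\le i\le b$. If $t(f^iL)<\varepsilon$ for all $i\in[a,b]$ within distance $m$ of $a$ or $b$, then $t(f^iL)<\varepsilon$ for all $i\in[a,b]$.*

*Proof.* Take $m$ and $\delta<\varepsilon$ from Lemma 4.3 applied with $\varepsilon/2$. Let $B_\rho$ be the closed intrinsic ball of radius $\rho$ about a fixed point of $L$. The function
$$\rho\mapsto\max_{a\le i\le b}t(f^iB_\rho)$$
is continuous, and is at most $\delta$ at $\rho=0$. If the conclusion fails, this function equals $\varepsilon$ at some $\rho$. By hypothesis, the maximum is then attained at an index $i$ with $a+m<i<b-m$. Lemma 4.3 gives $t(f^iB_\rho)\le\varepsilon/2$, a contradiction. ∎

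## 5. The covering argument

In §§5–6 we assume (C) or (G).

**Proposition 5.1.** *For each $\sigma>0$ there is $\delta>0$ as follows. If a leaf $L$ satisfies $f^iL\subset N_\delta(K)$ for all $i\ge0$, then each $y\in L$ has a compact connected neighborhood $B$ in $L$ with $t(f^iB)\le\sigma$ for all $i\ge0$.*

### Proof under (C)

Put $r=\min(r_*,\sigma/4)$ and $\eta=\eta(r)$.

*Claim.* Let $C\subset K$ and $L'\subset N_\eta(C)$ be leaves. If $(e,z,w)$ is an $su$-path of length at most $\eta$ with $e\in L'$ and $w\in C$, then
$$L(z)\subset W^s_r(L')\cap W^u_r(C).\tag{3}$$

To prove this, let $g\in[\eta,r]$ be a gap of $L'\cup C$. Consider the points of $L(z)$ that are corners of $su$-paths from $L'$ to $C$ of length at most $g$. This set contains $z$ and is closed by (P2). Each such path has length strictly less than $g$. By (C), both its legs slide continuously when the corner moves in its leaf, so the set is also open. It is therefore all of $L(z)$, which proves (3).

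*Constants.* Choose $N$ with $\lambda_u^Nr\le\eta/2$ and $\lambda_s^N\le1/2$. Put
$$h=f^N,\qquad D=\max\|Dh^{-1}\|,\qquad A'=A(A+1).$$
Choose $\delta$ so small that
$$(A+1)\delta\le r_0,\qquad (1+D)A'\delta\le\eta,\qquad AA'\delta\le r/2,$$
and that $d_H(L(k),L(k'))\le\eta/2$ whenever $k,k'\in K$ and $d(k,k')\le(1+D)\delta$.

*Shadowing.* Given $y\in L$, choose $k_i\in K$ with $d(h^iy,k_i)\le\delta$ for $i\ge0$, and put $C_i=L(k_i)$. Then
$$d_H(h^{-1}C_{i+1},C_i)\le\eta/2.\tag{4}$$

Fix $n$. By (P1) with $s$ and $u$ exchanged, an unstable leg followed by a stable leg joins $h^ny$ to the center plaque of $k_n$. Write the corner of this path as $h^ny'$. Then
$$d^u(h^iy,h^iy')\le A\delta\,\lambda_u^{(n-i)N}\qquad(0\le i\le n).\tag{5}$$
For $0\le i\le n$, write $\Pi(h^iy',k_i)=(h^iy',z_i,w_i)$. These paths have length at most $A'\delta$. Put $L_i=L(z_i)$. Uniqueness in (P1) gives $z_n=w_n$, so $L_n=C_n$.

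We show by downward induction that
$$L_i\subset W^s_r(h^{-1}L_{i+1})\cap W^u_r(C_i)\qquad(0\le i<n).\tag{6}$$
Suppose $L_{i+1}\subset W^u_r(C_{i+1})$. By (4) and the choice of $N$, we have $h^{-1}L_{i+1}\subset N_\eta(C_i)$. Both $h^{-1}z_{i+1}$ and $z_i$ lie in $W^s(h^iy')$. So $(h^{-1}z_{i+1},z_i,w_i)$ is an $su$-path from $h^{-1}L_{i+1}$ to $C_i$, of length at most $(1+D)A'\delta\le\eta$. Now (3) gives (6).

*Conclusion.* Let $B'$ be the closed intrinsic ball of radius $\rho=r/(2A)$ about $y'$ in $L(y')$. Apply (C) to the stable leg from $y'$ to $z_0$. Since $A(\rho+A'\delta)\le r$, we get $B'\subset W^s_r(L_0)$.

Let $0\le j<nN$ and $l=\lfloor j/N\rfloor$. By the stable inclusions in (6), every point of $f^jB'$ is within distance
$$r+r\sum_{i=0}^{l}\lambda_s^{\,j-iN}\le3r$$
of $f^{j-(l+1)N}L_{l+1}$. The exponent $j-(l+1)N$ is negative and $L_{l+1}\subset W^u_r(C_{l+1})$. Hence
$$f^jB'\subset N_{4r}\bigl(f^{j-(l+1)N}C_{l+1}\bigr).$$

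The right side is closed and does not depend on $n$. As $n\to\infty$, (5) gives $y'\to y$. Let $B$ be the closed intrinsic ball of radius $\rho/2$ about $y$ in $L$. Each of its points is a limit of points of the balls $B'$. Therefore $t(f^jB)\le4r\le\sigma$ for all $j\ge0$. ∎

### Proof under (G)

By (U), choose $\tau\in(0,\varepsilon_*]$ such that any union of sets of thickness at most $\tau$ with a common point has thickness at most $\sigma$. Since $\kappa_+\lambda_u<1$, there are integers $N$ and $q$ with
$$q>\kappa_+^N,\qquad q\,r_*\lambda_u^N<\tau.$$

*Claim.* There are $m$ and $\delta\in(0,\tau/2]$ as follows. Suppose a continuum $S\subset N_\delta(K)$ is a union of at most $q$ continua $S_k$, each satisfying $t(f^iS_k)\le\tau$ for $-m\le i\le N$. Then $t(S)\le\tau$.

Otherwise, Hausdorff limits give a continuum $\Gamma=\Gamma_1\cup\dots\cup\Gamma_q\subset K$ with $t(\Gamma)\ge\tau$, where each $\Gamma_k$ is a continuum and $t(f^i\Gamma_k)\le\tau$ for all $i\le N$. Apply Lemma 4.2 to each $\Gamma_k$. Since $\Gamma$ is connected, any two leaves meeting it are at Hausdorff distance at most $q\,r_*\lambda_u^N<\tau$. This contradicts $t(\Gamma)\ge\tau$ and proves the claim.

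Let $B$ be a closed coordinate ball about $y$ in $L$, so small that $\operatorname{diam}f^iB\le\tau/2$ for $0\le i\le m$. Then $t(f^iB)\le\tau$ for these $i$. Let $\gamma:[0,1]\to B$ be a radial arc. Define the covering number $\nu_n$ as the least number of closed intervals $I$ in a subdivision of $[0,1]$ such that each satisfies
$$t(f^i\gamma(I))\le\tau\qquad(0\le i\le n).$$
Subsets of $N_\delta(K)$ of diameter at most $\tau/2$ have thickness at most $\tau$. So (G) gives
$$\nu_n\le1+\frac2\tau\sum_{i=0}^n\operatorname{length}(f^i\gamma)=O(\kappa_+^n).\tag{7}$$

Take a subdivision realizing $\nu_{n+N}$ and merge consecutive intervals in blocks of $q$, the last block possibly being shorter. Each block $I$ satisfies $t(f^i\gamma(I))\le\tau$ for $0\le i\le n$. This follows from the choice of $B$ when $i<m$, and from the claim when $i\ge m$. Therefore $\nu_n\le\lceil\nu_{n+N}/q\rceil$, which gives
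$$\nu_{n+N}-1\ge q\,(\nu_n-1).$$

If some $\nu_n\ge2$, then $\nu_{n+kN}>q^k$ for all $k$, contradicting (7). So $\nu_n=1$ for all $n$, and $t(f^i\gamma)\le\tau$ for all $i\ge0$. The radial arcs cover $B$ and all contain $y$. Hence $t(f^iB)\le\sigma$ for all $i\ge0$. ∎

### From plaques to whole leaves

**Proposition 5.2.** *For each $\varepsilon>0$ there is $\delta>0$ as follows. If a leaf $L$ satisfies $f^iL\subset N_\delta(K)$ for all $i\ge0$, then $t(f^iL)\le\varepsilon$ for all sufficiently large $i$. The same holds for $f^{-1}$.*

*Proof.* By (U), choose $\sigma\le\varepsilon$ such that the union of two intersecting sets of thickness at most $\sigma$ has thickness at most $\varepsilon_*$. Take $m$ and $\delta$ so that Lemma 4.3 and Proposition 5.1 both hold with the bound $\sigma$.

Cover $L$ by finitely many sets $B_1,\dots,B_p$ given by Proposition 5.1. Since $L$ is connected, we can order them so that $B_{k+1}$ meets $S_k=B_1\cup\dots\cup B_k$. We claim that
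$$t(f^iS_k)\le\sigma\qquad\text{for } i\ge(k-1)m.$$
This holds for $k=1$. If it holds for $k$, then $t(f^iS_{k+1})\le\varepsilon_*$ for $i\ge(k-1)m$. Lemma 4.3 improves this to $t(f^iS_{k+1})\le\sigma$ for $i\ge km$. Since $S_p=L$, the result follows. The hypotheses are symmetric in time, so it also holds for $f^{-1}$. ∎

The waiting time in Proposition 5.2 depends on the leaf, but $\delta$ does not.

## 6. Proof of Theorem C

**Proposition 6.1.** *For each nonempty invariant Hausdorff set $K$ there is $\delta>0$ such that every compact invariant saturated set $X\subset N_\delta(K)$ is Hausdorff.*

*Proof.* Choose $\sigma\le\varepsilon_*$ from (U), applied with $\eta_*$. Take $\delta$ small enough for Lemma 4.4 with $\sigma$ and for Proposition 5.2 with $\sigma/2$, in both time directions. Each leaf $L\subset X$ has $t(f^iL)<\sigma$ for all large $|i|$. By Lemma 4.4, every leaf in $X$ has thickness less than $\sigma$.

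Fix $x\in X$ and $n\in\mathbb N$. If $y\in X$ is close enough to $x$, then
$$d(f^ix,f^iy)\le\sigma\quad\text{and}\quad|f^i\Pi(y,x)|\le\eta_*\qquad(|i|\le n).$$
For these $i$, the set $f^i(L(x)\cup L(y))$ has thickness at most $\eta_*$, so it has a gap $g_i\in[\eta_*,r_*]$.

Consider the points of $L(y)$ from which there is an $su$-path $P$ ending in $L(x)$ with $|f^iP|\le g_i$ for all $|i|\le n$. This set contains $y$ and is closed by (P2). It is open by (P1), because the inequalities are strict. So it is all of $L(y)$.

Each such path has length at most $r_*(\lambda_s^n+\lambda_u^n)$. Hence $L(y)$ lies in the neighborhood of $L(x)$ of that radius. Since $n$ is arbitrary, this and (F1) prove continuity at $x$. ∎

**Proposition 6.2.** *Let $K\subset X$ be compact invariant saturated sets. If $K$ is Hausdorff and $v|_X$ is locally bounded at every point of $X\setminus K$, then $X$ is Hausdorff.*

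*Proof.* By (F3), the map $x\mapsto L(x)$ on $X$ is continuous at the points of $X\setminus K$. So assume $K\ne\emptyset$, and let $y_j\in X$ converge to $x\in K$.

It suffices to show that $t(L(y_j))\to0$. Indeed, then $L(y_j)\subset N_{o(1)}(C_j)$ for leaves $C_j\subset K$. These contain points tending to $x$, so $C_j\to L(x)$. With (F1), this gives $L(y_j)\to L(x)$.

Suppose instead, after passing to a subsequence, that $t(L(y_j))\ge\varepsilon$ for some $\varepsilon\in(0,\varepsilon_*]$. Take $m$ and $\delta$ from Lemma 4.4. Decrease $\delta$ so that Proposition 5.2 holds with $\varepsilon/2$ in both time directions. Put
$$Y=\operatorname{sat}\{y\in X:\ d(y,K)\ge\delta\}.$$
By hypothesis $v$ is bounded on $Y$, so $Y$ is compact by (F3). It is disjoint from $K$. Every leaf of $X$ outside $Y$ lies entirely in $N_\delta(K)$.

Let
$$a_j=\sup\{i\le0: f^iy_j\in Y\},\qquad b_j=\inf\{i\ge0: f^iy_j\in Y\},$$
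with infinite values allowed. Since $y_j\to x\in K$ and $K$ is invariant, $a_j\to-\infty$ and $b_j\to+\infty$. For $a_j<i<b_j$ we have $f^iL(y_j)\subset N_\delta(K)$.

We claim that, along a subsequence, $(a_j,0)$ contains $m+1$ consecutive integers $i$ with $t(f^iL(y_j))<\varepsilon$.

- If $a_j=-\infty$ for infinitely many $j$, this is Proposition 5.2 for $f^{-1}$.
- Otherwise, pass to a subsequence with $f^{a_j}y_j\to p\in Y$. By (F3), $f^{a_j}L(y_j)\to L(p)$ in $d_H$. Hence $f^iL(p)\subset N_\delta(K)$ for all $i\ge1$. Proposition 5.2 gives $n\ge1$ with $t(f^iL(p))\le\varepsilon/2$ for $n\le i\le n+m$. For large $j$ it follows that $t(f^{a_j+i}L(y_j))<\varepsilon$ for these $i$, and that $a_j+n+m<0$.

In the same way, along a further subsequence, $(0,b_j)$ contains such a block of integers. Lemma 4.4 now gives $t(L(y_j))<\varepsilon$, a contradiction. ∎

*Proof of Theorem C.* Suppose that $M$ is not Hausdorff. Let $\mathcal X$ be the family of compact invariant saturated sets that are not Hausdorff. It contains $M$, and its members are nonempty.

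The intersection $K$ of a chain in $\mathcal X$ is nonempty, and every neighborhood of $K$ contains a member of the chain. By Proposition 6.1, $K$ is not Hausdorff. So Zorn's lemma gives a minimal element $X\in\mathcal X$.

Now let $K$ be the set of points of $X$ at which $v|_X$ is not locally bounded. It is closed, and it is saturated by (F1). It is invariant because $(v\circ f)/v$ is bounded above and away from zero.

By (F2) and Baire's theorem, one of the closed sets $X\cap\{v\le n\}$ has interior in $X$. Thus $K\neq X$, and by minimality $K$ is Hausdorff. Proposition 6.2 then shows that $X$ is Hausdorff, a contradiction.

Hence $M$ is Hausdorff, and $v$ is bounded by (F4). ∎

## 7. Chain recurrence implies (C)

Assume that every point of $M$ is chain recurrent.

**Step 1.** *A nonempty compact invariant set $Z$ saturated by $W^c$ and $W^u$ equals $M$.*

If $k\in Z$ and $d(x,k)\le r_0$, the corner of $\Pi(x,k)$ lies in $Z$. Choose $n$ with $A\lambda_s^n\le1/2$. Then
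$$d(f^nx,Z)\le\tfrac12\,d(x,Z)\qquad\text{for }x\in N_{r_0}(Z).$$
If $Z\ne M$, connectedness gives a point $x$ with $d(x,Z)=\rho\in(0,r_0]$. Every $\rho/4$-pseudo-orbit of $f^n$ starting at $x$ stays in $N_{3\rho/4}(Z)$ after its first step, so it never returns to $x$. This is impossible, since $f$ and $f^n$ have the same chain recurrent set.

**Step 2.** *There are a compact set $Q$, with $v$ bounded on a neighborhood of $Q$, and a dense set $R$ of points whose forward and backward orbits both visit $Q$ infinitely often.*

Call a nonempty open saturated set *good* if $v$ is bounded on it. By (F1), (F2) and Baire's theorem, every nonempty open saturated set contains a good set.

For a good set $G$, let $\Omega$ be the set of limits of sequences $f^{n_j}x_j$, where $n_j\to+\infty$ and the $x_j$ lie in a compact subset of $G$. The set $\Omega$ is nonempty and invariant. It is $W^c$-saturated by (F1) and (F3).

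It is also $W^u$-saturated. Indeed, a point in the unstable leaf of $\lim f^{n_j}x_j$ is a limit of points $f^{n_j}x_j'$ at bounded unstable distance from $f^{n_j}x_j$. Then $d(x_j,x_j')\to0$, so the $x'_j$ eventually lie in a compact subset of $G$.

By Step 1, $\overline\Omega=M$. So $f^nG$ meets any given nonempty open set for arbitrarily large $n$.

Choose a closed ball $B$ of $M$ inside a good set. Put $Q=\operatorname{sat}B$ and $G_0=\operatorname{sat}(\operatorname{int}B)$. Then $Q$ is compact and $G_0$ is good. For each $N$, the open set $\bigcup_{n\ge N}f^nG_0$ is dense. The open set $\bigcup_{n\ge N}f^{-n}G_0$ is saturated and meets every good set, so it is dense too. Let $R$ be the intersection of all these sets.

**Step 3.** *Condition (C) holds.*

Let $x\in R$, $d^s(x,y)<r_0/2$ and $d^c(x,x')<r_0/2$. Join $x$ to $x'$ by a path $\gamma:[0,1]\to L(x)$ of length less than $r_0/2$, and put $P_\theta=\Pi(\gamma(\theta),y)$. Then $P_0=(x,y,y)$, so $|f^nP_0|\to0$. Suppose that $P_1$ has a nontrivial unstable leg. Then $|f^nP_1|\to\infty$.

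Choose $n_j\to\infty$ with $f^{n_j}x\to p\in Q$. Then also $f^{n_j}y\to p$. Since $v$ is bounded near $Q$, (F3) shows that both $f^{n_j}L(x)$ and $f^{n_j}L(y)$ converge to $L(p)$.

By (P3), $L(p)$ has a gap $g\le r_0$. By (P2) and the intermediate value theorem, for large $j$ there is $\theta_j$ with $|f^{n_j}P_{\theta_j}|=g$. A subsequential limit of these paths has length $g$ and both endpoints in $L(p)$, a contradiction.

So $\Pi(x',y)$ consists of a stable leg only. Since $R$ is dense and the foliations and $\Pi$ are continuous, the same holds for all $x\in M$.

If instead $d^u(x,y)<r_0/2$, the same argument with backward iterates shows that $\Pi(x',y)$ consists of an unstable leg only. Thus (C) holds, and the proof of Theorem A is complete. ∎

## References

- [BB] D. Bohnet, C. Bonatti, *Partially hyperbolic diffeomorphisms with a uniformly compact center foliation: the quotient dynamics*, Ergodic Theory Dynam. Systems 36 (2016). arXiv:1210.2835.
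- [Br] M. Brin, *On dynamical coherence*, Ergodic Theory Dynam. Systems 23 (2003).
- [BW] K. Burns, A. Wilkinson, *Dynamical coherence and center bunching*, Discrete Contin. Dyn. Syst. 22 (2008).
- [Ca1] P. D. Carrasco, *Compact dynamical foliations*, Ergodic Theory Dynam. Systems 35 (2015). arXiv:1105.0052.
- [Ca2] P. D. Carrasco, *Normally hyperbolic circle foliations*, arXiv:1406.5259.
- [DM] V. De Martino, S. Martinchich, *Codimension one compact center foliations are uniformly compact*, Ergodic Theory Dynam. Systems 40 (2020). arXiv:1809.02355.
- [Ep1] D. B. A. Epstein, *Periodic flows on three-manifolds*, Ann. of Math. 95 (1972).
- [Ep2] D. B. A. Epstein, *Foliations with all leaves compact*, Ann. Inst. Fourier 26 (1976).
- [EV] D. B. A. Epstein, E. Vogt, *A counterexample to the periodic orbit conjecture in codimension 3*, Ann. of Math. 108 (1978).
- [Go] A. Gogolev, *Partially hyperbolic diffeomorphisms with compact center foliations*, J. Mod. Dyn. 5 (2011). arXiv:1104.5464.
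- [HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.
- [JK] T. Jäger, G. Keller, *Random minimality and continuity of invariant graphs in random dynamical systems*, arXiv preprint, November 2012.
- [Ka] H. Kato, *Continuum-wise expansive homeomorphisms*, Canad. J. Math. 45 (1993).
- [Ma] R. Mañé, *Expansive homeomorphisms and topological dimension*, Trans. Amer. Math. Soc. 252 (1979).
- [RRU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *A survey of partially hyperbolic dynamics*, Fields Inst. Commun. 51 (2007).
- [Sc] S. J. Schreiber, *On growth rates of subadditive functions for semiflows*, J. Differential Equations 148 (1998).
- [SS] R. Sturman, J. Stark, *Semi-uniform ergodic theorems and applications to forced systems*, Nonlinearity 13 (2000).
- [Su] D. Sullivan, *A counterexample to the periodic orbit conjecture*, Publ. Math. IHÉS 46 (1976).
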